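\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\per}{\operatorname{per}}
\begin{document}

\begin{center}
{\Large\bf Pair correlations in the interacting dilute Bose gas: Bunching and short-range repulsion across the condensation temperature}\\[4mm]
{\small (Claude. Autonomous unpublished manuscript)}
\end{center}

\begin{abstract}
The Feynman--Kac formula and a deformation of the potential at fixed scattering length $a$ are used to determine the pair distribution function $g(r)$ of a dilute Bose gas with arbitrary spin and a bounded, finite-range repulsion. We prove that, in the thermodynamic limit at density $n$, $g(r)$ is the square of the zero-energy scattering solution times the ideal-gas function of Bosse, Pathak, and Singh, up to an error $O((na^3)^{1/72})$. The error is uniform over all distances and over compact ranges of $T/T_c>0$, including the transition. The grand canonical condensate fluctuations, which had to be removed by hand for the ideal gas, are shown to be suppressed by the interaction. This establishes for interacting atoms the decrease of bunching on cooling below $T_c$.
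\end{abstract}

\noindent\emph{Introduction}: Atomic versions of the Hanbury Brown--Twiss experiment \cite{hbt} have made the pair correlations of ultracold gases directly measurable. Metastable helium shows bunching above the condensation temperature and a flat correlation in the condensate \cite{sch}, and bosonic bunching has been contrasted with fermionic antibunching in one apparatus \cite{jel}. Such data are usually interpreted with the ideal gas. Real atoms interact, however, and the condensed ideal gas is a singular starting point, since its grand canonical number fluctuations are macroscopic \cite{zuk}.

Bosse, Pathak, and Singh \cite{bps} obtained $g(r)$ for ideal quantum gases at all temperatures, extending the expressions of Landau and Lifshitz \cite{ll}. Below $T_c$ their derivation replaces the grand canonical condensate fluctuations by canonical ones. For interacting bosons, Naraschewski and Glauber \cite{ng} and Holzmann and Castin \cite{hc} proposed approximations that multiply an ideal-gas or Hartree--Fock result by a two-body scattering factor, and $g(r)$ has been simulated in Ref.~\cite{gcl}. Rigorous results are more restricted. Seiringer \cite{s06} proved a one-sided bound on averaged pair counts, valid for bosons above $T_c$. The two-body density matrix is known in the Gross--Pitaevskii limit with almost complete condensation \cite{bln}. For $T$ of order $T_c$, Deuchert, Nam, and Napi\'orkowski \cite{dnn} determined it in the mean-field limit, where Deuchert, Napi\'orkowski, and Ruba \cite{dnr} also proved that the local statistics become those of the ideal gas. In that limit the potential has the range of the whole box and a strength $1/N$. For a fixed potential in infinite volume, the free energy is known to first order in $a$ \cite{s08,yin,bbcd}, and an upper bound includes the next term \cite{bos}; these works do not give $g(r)$. The purpose of this report is to determine $g(r)$ in this last setting, pointwise and at all distances. To our knowledge this has not been done before.

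Our method starts from a rough bound on the number of particles in a small cube. With this bound, the Feynman--Kac formula gives approximately closed equations for the one- and two-body density matrices. Iterating them yields $g(r)$ up to one unknown term, the covariance of a smeared density. That term is shown to be small by deforming the potential into a soft one of equal scattering length. The only many-body result we use without proof is the Lieb--Yngvason bound \cite{ly}. In particular, long-range order is not assumed. The consequences for the ``Bose pile'' of Ref.~\cite{bps} are discussed at the end.

\medskip
\noindent\emph{Basic Expressions}: We consider bosons with $g_s=2s+1$ spin states in a periodic cube of side $L$. Units are chosen so that $\hbar^2/2m=k_BT=1$, which makes the thermal wavelength $\Lambda=\sqrt{4\pi}$. The Hamiltonian is
\begin{equation}
H=-\sum_i\Delta_i+\sum_{i<j}v(x_i-x_j),\qquad v(x)=a^{-2}v_1(x/a).
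\end{equation}
The fixed profile $v_1\ge0$ is measurable, bounded, radial, of finite range, and bounded away from zero near the origin. Its scattering length is $1$, so that of $v$ is $a$. The scattering solution $\varphi$ obeys $2\Delta\varphi=v\varphi$ and equals $1-a/r$ beyond the range of $v$, where $r=|x|$. Averages are grand canonical, with $\cH=H-\mu N$, $Z=\Tr e^{-\cH}$, and the fugacity $\lambda=e^\mu$ fixed by $\av N=nL^3$. The positivity of $v$ near the origin makes $Z$ finite for every $\mu$. The pair distribution function is defined by
\begin{equation}
n^2g(x)=\sum_{\sigma,\sigma'}\av{\psi^\dagger_\sigma(x)\psi^\dagger_{\sigma'}(0)\psi_{\sigma'}(0)\psi_\sigma(x)},\qquad x\in[-L/2,L/2]^3 .
\end{equation}

Let $T_c$ be the critical temperature of the ideal gas and $C_0=\max\{0,1-(T/T_c)^{3/2}\}$ its condensed fraction. With $p_t(x)=(4\pi t)^{-3/2}e^{-x^2/4t}$, the bosonic result of Ref.~\cite{bps} reads
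\begin{equation}\label{ideal}
g_0=1+\frac{F^2-C_0^2}{g_s},\qquad F=C_0+\frac Gn,\qquad G=g_s\sum_{j\ge1}\lambda_0^j\,p_j ,
\end{equation}
where $\lambda_0=e^{\mu_0}\le1$ is fixed by $F(0)=1$. The function $G$ is Lipschitz and $0\le G\le C/(1+r)$. We abbreviate $I=n^2g_0(0)$.

Our basic result is the following. \emph{Fix $v_1$, $g_s$, and $0<\tau<1$. There are constants $C$ and $a_0>0$ such that, for $0<a\le a_0$ and $\tau\le T/T_c\le1/\tau$,}
\begin{equation}\label{main}
\limsup_{L\to\infty}\ \sup_x\left|g(x)-\varphi(x)^2\left[1+\frac{F^2(x)-C_0^2}{g_s}\right]\right|\le Ca^{1/24}.
\end{equation}
In our units $n$ lies in a fixed compact subset of $(0,\infty)$, so the right-hand side is of order $(na^3)^{1/72}$. In the proof, $c$, $C$, and the constants in $O(\cdot)$ depend only on $v_1$, $g_s$, and $\tau$. We take $a$ small and then $L$ large. Heat kernels on the box are periodized, and corrections that vanish as $L\to\infty$ are absorbed in the errors. These corrections are uniform in $x$ and in the potentials used below.

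We need a class of potentials containing $v$. Put
\[
\delta=a^{1/12},\qquad u(x)=6a\delta^{-3}\,\mathbf 1(r\le\delta),\qquad \int u=8\pi a .
\]
Call a radial potential $w$ \emph{admissible} if $w\le C_*(v+u)$ and either $w\ge v/C_*$ or $w\ge u/C_*$. The constant $C_*\ge1$ is specified later and depends only on $v_1$. Such a $w$ vanishes for $r>\delta$. Its scattering solution satisfies
\begin{equation}\label{scat}
\varphi_w(x)=\mathbf E_x\exp\Big(-\int_0^\infty w(y_t)\,dt\Big),\qquad 1-\varphi_w=\tfrac12\,\cG(w\varphi_w).
\end{equation}
Here $y_t$ is the Brownian motion with generator $2\Delta$, and $\cG$ is convolution with $1/(4\pi r)$. Since $\mathbf E_x\int_0^\infty w(y_t)dt=\frac12\cG w\le C$, Jensen's inequality gives $c\le\varphi_w\le1$. Consequently
\begin{equation}\label{size}
ca\le\int w\varphi_w^2\le\int w\le Ca .
\end{equation}
From now on, averages refer to the Gibbs state of density $n$ with an admissible potential $w$, and $g_w$ is its pair distribution function.

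Let $f[w]$ be the minimum of (energy $-$ entropy)$/L^3$ over states of mean density $n$, and put $e[w]=f[w]-f[0]$. The minimum is attained by the Gibbs state and is convex in $n$, with derivative $\mu$. Using the Gibbs state of $w$ as a trial state for $w'$ gives
\begin{equation}\label{var}
f[w']-f[w]\le\frac{n^2}2\int(w'-w)\,g_w .
\end{equation}
It follows that
\begin{equation}\label{born}
0\le\frac{n^2}2\int w\,g_w\le e[w]\le\frac I2\int w+o(1)\qquad(L\to\infty).
\end{equation}
The lower bound on $e[w]$ is Eq.~(\ref{var}) with $w'=0$. For the upper bound, take the ideal Gibbs state and replace its zero-momentum factor by a coherent state in one spin component, with the same mean occupation $n_0L^3$. The entropy drops by $O(\log L)$. If $G_L$ is the spin-summed one-body function of the nonzero modes, then $|G_L|\le n-n_0$, and Wick's theorem gives the pair density
\[
n^2+(G_L^2+2n_0G_L)/g_s\le n^2+(n^2-n_0^2)/g_s .
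\]
The last expression tends to $I$, because $n_0\to nC_0$.

Equation (\ref{born}) also controls the chemical potential. The limit of $f[0]$ has derivative $\mu_0(n)$. This is Lipschitz in $n$, since $dn/d\mu_0\ge n$ above $T_c$ and $\mu_0=0$ below $T_c$. We bound $\mu$ by the difference quotients of $f[w]$ between $n$ and $n\pm\sqrt a$, and use $0\le e[w]\le Ca$ at these densities. The result is
\begin{equation}\label{mu}
|\mu-\mu_0|\le C\sqrt a,\qquad\text{and in particular}\qquad \mu\le C\sqrt a .
\end{equation}

\medskip
\noindent\emph{Local Particle Numbers}: Let $N_Q$ count the particles in the unit cube $Q$ centered at the origin, and put $m_k=\av{(1+N_Q)^k}$. We prove in three steps that
\begin{equation}\label{moments}
m_3\le Ca^{-3/4}\,m_2 .
\end{equation}

(i) Let $\cE(k)$ be the lowest energy of $k$ particles in $Q$ with Neumann boundary conditions. For integers $q$ of order $a^{-1/2}$ we claim that $\cE(q)\ge caq^2$.

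The Lieb--Yngvason theorem \cite{ly} states that $q$ particles with potential $v$ in a Neumann cube of side $l$ have energy at least $4\pi aq^2l^{-3}(1-CY^{1/17})$. Here $Y=4\pi qa^3/(3l^3)$, and the conditions are that $Y$ be small and $l/a>C'Y^{-6/17}$. They hold for $l=1$, since then $Y$ is of order $a^{5/2}$. This proves the claim if $w\ge v/C_*$, because the Hamiltonian with $w$ is at least $1/C_*$ times that with $v$.

If $w\ge u/C_*$, divide $Q$ into $M\le C\delta^{-3}\ll q$ cells of diameter at most $\delta$. At least $(q^2/M-q)/2\ge q^2/(4M)$ pairs share a cell, and each contributes at least $6a\delta^{-3}/C_*$. This proves the claim in the second case.

Since $w\ge0$, $\cE$ is superadditive, so that $\cE(k)\ge\lfloor k/q\rfloor\cE(q)\ge caq(k-q)$. For any fixed $C_1$, the choice $q=\lceil C_1/(c\sqrt a)\rceil$ gives
\begin{equation}\label{stab}
\cE(k)\ge C_1\sqrt a\,k-C_2\qquad\text{for all }k,
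\end{equation}
with $C_2$ independent of $a$.

(ii) For a bounded function $W$, write $N(W)=\sum_iW(x_i)$ and
\[
\Phi(W)=\log\big(Z^{-1}\Tr e^{-\cH+N(W)}\big).
\]
The functional $\Phi$ is convex, increasing, and translation invariant, and $\Phi(0)=0$. Fix a smooth $h\ge0$, supported in $r\le2$ and equal to a constant $h_0>0$ on $Q$. Take it so small that $W_0=h+|\nabla h|^2\le1/(8r^2)$.

Let $B$ and $B'$ be cubes centered at the origin, of sides $\ell=\lceil a^{-1/4}\rceil$ and $3\ell$. Choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_2=1$ on $B$, $\chi_2$ is supported in $B'$, and
\[
|\nabla\chi_1|^2+|\nabla\chi_2|^2\le U\equiv C_3\ell^{-2}\mathbf 1_{B'} .
\]
Put $W=W_0+54\,C_3\ell^{-2}\mathbf 1_B$.

The one-particle isometry $\phi\mapsto\chi_1\phi\oplus\chi_2\phi$ induces an isometry $\mathcal V$ from the Fock space of the box into its tensor product with the Fock space of $B'$ (geometric localization \cite{lew}). Let $H^D$ be the Dirichlet Hamiltonian in $B'$, and put $\cH'=H^D-N(\mu+U+W)$. Then
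\[
\cH-N(W)\ \ge\ \mathcal V^\dagger\big\{[\cH-N(U)]\otimes1+1\otimes\cH'\big\}\mathcal V .
\]
For the one-body terms, this follows from $-\Delta=\sum_\alpha[\chi_\alpha(-\Delta)\chi_\alpha-|\nabla\chi_\alpha|^2]$ and $\chi_2^2W=W$. The pair potential on the right is multiplied by $\sum_\alpha\chi_\alpha^2(x_i)\chi_\alpha^2(x_j)\le1$. The min--max principle now gives
\[
\Phi(W)\le\Phi(U)+\log\Tr e^{-\cH'} .
\]
The cube $B'$ consists of $27$ translates of $B$, so $U$ is at most $1/54$ times a sum of $27$ translates of $W$. Convexity then yields $\Phi(U)\le\Phi(W)/2$.

To estimate the last trace, note that $\mu+U+W\le W_0+C\sqrt a$ by Eq.~(\ref{mu}). Half of the kinetic energy dominates $N(W_0)$, by Hardy's inequality. A further quarter, together with the interaction, is at least $C\sqrt a\,N-C\ell^3$. This follows by dividing $B'$ into Neumann unit cubes and applying Eq.~(\ref{stab}) with $C_1$ large. The last quarter describes an ideal Dirichlet gas at zero chemical potential. The logarithm of its partition function is at most $C\ell^3$, as one sees by bounding the mode sum by an integral. Hence
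\begin{equation}\label{phi}
\Phi(W_0)\le\Phi(W)\le2\log\Tr e^{-\cH'}\le Ca^{-3/4}.
\end{equation}

(iii) We pass from $\Phi$ to an equal-time average by the exponential weights of Davies \cite{dav}. In a sector of fixed $N$, put $\Psi_t=e^{tN(h)}e^{-t\cH}\Psi$. For $0<t\le1/2$,
\begin{align*}
\frac d{dt}\|\Psi_t\|^2&=-2\big(\Psi_t,[\cH-N(h+t^2|\nabla h|^2)]\Psi_t\big)\\
&\le-2\big(\Psi_t,[\cH-N(W_0)]\Psi_t\big).
\end{align*}
The same calculation applies to the $j$-fold antisymmetric tensor power of the sector. Integrated up to $t=1/2$, it shows that the product of the $j$ largest eigenvalues of $e^{N(h)/2}e^{-\cH}e^{N(h)/2}$ is at most the corresponding product for $e^{-\cH+N(W_0)}$. Inequalities between all such products imply the inequality between the sums \cite{sim}. Summing over $N$, we obtain
\[
\av{e^{h_0N_Q}}\le\av{e^{N(h)}}\le e^{\Phi(W_0)}\le\exp(Ca^{-3/4}).
\]
If $C'$ is large enough, the event $N_Q>C'a^{-3/4}$ therefore contributes $O(1)$ to $m_3$. Its complement contributes at most $(1+C'a^{-3/4})m_2$. This proves Eq.~(\ref{moments}).

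\medskip
\noindent\emph{Relations for the Density Matrices}: The path estimates below follow the ideas of Ginibre \cite{gin} and of Seiringer and Ueltschi \cite{su}; see also Ref.~\cite{nnss}. Their comparisons with the free gas require $\lambda<1$. We compare with the interacting density matrices themselves, which allows $\lambda\ge1$.

Write $\xi=(x,\sigma)$, $X=(\xi_1,\dots,\xi_k)$, and $\psi(X)=\psi(\xi_1)\cdots\psi(\xi_k)$, and let integrals include spin sums. For $k\le3$ define
\[
\Gamma_k(X;Y)=\av{\psi(Y)^\dagger\psi(X)},\qquad A_k(X;Y)=\av{\psi(X)\psi(Y)^\dagger}.
\]
Let $E_k$ be the kernel of $e^{-H/2}$ for $k$ distinguishable particles. Its free counterpart $P_k\ge E_k$ is a product of kernels $p_{1/2}$. Put $\Omega=Z^{-1/2}e^{-\cH/2}$ and $(O,O')=\Tr O^\dagger O'$. We write $O\preceq O'$ when $O'-O$ has a nonnegative kernel in configuration space.

In the Feynman--Kac formula for $E_{k+N}$, let $\mathcal W\ge0$ be the time integral of the interaction between the first $k$ paths and the other $N$. Dropping $\mathcal W$ gives
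\begin{equation}\label{up}
0\preceq\psi(X)\Omega\preceq S(X)\equiv\lambda^{k/2}\,\Omega\int E_k(X,X')\psi(X')\,dX' .
\end{equation}
To bound the difference, use $1-e^{-\mathcal W}\le\mathcal W$ and write $\mathcal W$ as a sum over the $N$ other paths. In each term, drop from the exponential all interactions involving that path or the first $k$ paths. This gives
\begin{equation}\label{down}
S(X)-\psi(X)\Omega\preceq\lambda^{\frac{k+1}2}\!\int R_k(X\xi,X'\xi')\,\psi^\dagger(\xi)\,\Omega\,\psi(X'\xi')\,d\xi\,dX'd\xi' .
\end{equation}
Here $R_k\ge0$ is the kernel of $k+1$ free Brownian bridges weighted with $\int_0^{1/2}\sum_{i\le k}w(x_i(t)-x(t))\,dt$. The sum over the $N$ paths is supplied by the symmetrization in $\psi^\dagger(\xi)$. Integrating over the endpoints and over the starting point of the extra path, we have
\begin{equation}\label{mass}
\int R_k\,d\xi\,dX'd\xi'=\tfrac12kg_s\int w\le Ca .
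\end{equation}

We first show that
\begin{equation}\label{sup}
\sup\Gamma_k\le Cm_k,\qquad \sup A_kP_k\le Cm_k .
\end{equation}
Since $\Gamma_k(X;Y)=(\psi(Y)\Omega,\psi(X)\Omega)$, Eq.~(\ref{up}) bounds $\Gamma_k(X;X)^{1/2}$ by $C\|\Omega\psi(\phi_1)\cdots\psi(\phi_k)\|$, where the $\phi_i$ are translates of $p_{1/2}$. Cut each $\phi_i$ into pieces supported in cubes of side between $1/2$ and $1$. The $L^2$ norms of the pieces have a bounded sum. For any $k$ normalized pieces, the squared norm is at most $\av{(N'+k)^k}\le Cm_k$, where $N'$ counts the particles in their cubes. The triangle inequality gives the first bound on the diagonal, and the Cauchy--Schwarz inequality gives it elsewhere. For the second bound, normal ordering expresses $A_k$ as a finite sum of products of delta functions with one $\Gamma_j$, where $j\le k$ and $\Gamma_0=1$. Each factor $p_{1/2}$ is then either evaluated by a delta function or integrated to $1$.

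Cyclicity of the trace gives $(S(Y),S(X))=\lambda^k(E_kA_kE_k)(X;Y)$. By Eq.~(\ref{up}), this exceeds $\Gamma_k(X;Y)$ by a nonnegative amount which is at most
\[
\big(S(Y),S(X)-\psi(X)\Omega\big)+\big(S(Y)-\psi(Y)\Omega,S(X)\big).
\]
Insert Eq.~(\ref{down}) in the first term and move $\psi^\dagger(\xi)$ to the other side of the scalar product. By Eq.~(\ref{up}) with $k=1$, and by Eq.~(\ref{sup}),
\[
\big(\psi(\xi)S(Y),\Omega\psi(X'\xi')\big)\le\lambda^{\frac{k+1}2}(A_{k+1}P_{k+1})(X'\xi';Y\xi)\le Cm_{k+1}.
\]
The second term is treated in the same way. With Eq.~(\ref{mass}) we obtain, uniformly in all arguments,
\begin{equation}\label{kms}
\Gamma_k=\lambda^kE_kA_kE_k+O(a\,m_{k+1}),\qquad k=1,2.
\end{equation}
By Eq.~(\ref{moments}), both errors are $O(\epsilon)$, where $\epsilon=a^{1/4}m_2$.

The scattering solution enters through $E_2$. Writing $\varphi_X=\varphi_w(x_1-x_2)$, we claim that
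\begin{equation}\label{two}
\int\big|E_2(X,X')-\varphi_XP_2(X,X')\big|\,dX'\le C\sqrt a .
\end{equation}
Apply $E_2$ to a function $\omega$ with $|\omega|\le1$. The interaction after time $t=a$ can be dropped at a cost $C\int_a^\infty t^{-3/2}dt\int w\le C\sqrt a$. The free evolution of $\omega$ over the remaining time has bounded derivatives, and the mean displacement up to time $a$ is $O(\sqrt a)$. We may therefore replace that evolution by $(P_2\omega)(X)$, again at a cost $C\sqrt a$. The factor left over is $\mathbf E\exp(-\int_0^aw\,dt)$. By Eq.~(\ref{scat}) and the first estimate, it equals $\varphi_X+O(\sqrt a)$. This proves Eq.~(\ref{two}). Together with Eq.~(\ref{sup}) and $E_2\le P_2$, it allows each $E_2$ in Eq.~(\ref{kms}) to be replaced by its approximation, with an error $O(\sqrt a\,m_2)$.

For a one-body kernel $O$, put
\[
(\per O)(X;Y)=O(\xi_1;\xi_1')O(\xi_2;\xi_2')+O(\xi_1;\xi_2')O(\xi_2;\xi_1'),\qquad Y=(\xi_1',\xi_2').
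\]
Introduce the cumulant $D=\Gamma_2-\per\Gamma_1$ and the smoothing map $\cP D=P_2DP_2$. The commutation relations give $A_1=1+\Gamma_1$ and $A_2=D+\per A_1$. Using Eq.~(\ref{kms}) first for $k=2$ and then for $k=1$, and noting that $|\Gamma_1|\le n$, we arrive at
\begin{equation}\label{closed}
\Gamma_2=\varphi_X\varphi_Y\big[\lambda^2\cP D+\per\Gamma_1\big]+O(\epsilon).
\end{equation}

\medskip
\noindent\emph{Analytic Expression for $g_w(r)$}: Apply $\cP$ to Eq.~(\ref{closed}). The bracket is $O(m_2)$, and $p_{1/2}*(1-\varphi_w)\le Ca$ by Eq.~(\ref{scat}). The factors $\varphi$ can thus be omitted under $\cP$, which leaves
\[
\cP D=\lambda^2\cP^2D+O(\epsilon).
\]
Let $J=\lceil a^{-1/6}\rceil$. Then $\lambda^j\le C$ for $j\le2J$ by Eq.~(\ref{mu}), while $J\epsilon=O(\delta m_2)$ and $J^{-1/2}\le\delta$. Since $\cP$ does not increase the supremum norm, iteration gives
\begin{equation}\label{iter}
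\Gamma_2=\varphi_X\varphi_Y\big[\lambda^{2J}\cP^JD+\per\Gamma_1\big]+O(\delta m_2).
\end{equation}

By spin symmetry, $\Gamma_1=\delta_{\sigma\sigma'}\gamma(x-x')/g_s$ with $\gamma(0)=n$. Iterating Eq.~(\ref{kms}) for $k=1$ yields
\[
\gamma=g_s\sum_{j=1}^J\lambda^jp_j+b+O(\delta m_2),\qquad b=\lambda^Jp_J*\gamma .
\]
The sum differs from $G$ by $O(J^{-1/2}+\sqrt{aJ})=O(\delta)$, because $|\lambda^j-\lambda_0^j|\le Cj\sqrt a$ for $j\le J$. Hence $\gamma=G+b+O(\delta m_2)$, and in particular $b(0)=nC_0+O(\delta m_2)$. Moreover, $|b|\le C$ and $|\nabla b|\le CJ^{-1/2}$. Since $G\le C/(1+r)$, we have $G(x)|b(x)-b(0)|\le C\delta$ at every distance. Therefore
\begin{equation}\label{exch}
\gamma^2-b^2=G^2+2nC_0G+O(\delta m_2)=n^2(F^2-C_0^2)+O(\delta m_2).
\end{equation}
No information on $b$ at large distances is needed here.

The kernel $\lambda^{2J}\cP^JD$ is the cumulant of the smeared fields $\tilde\psi_\sigma=\lambda^{J/2}p_{J/2}*\psi_\sigma$. Their density $\tilde\rho=\sum_\sigma\tilde\psi_\sigma^\dagger\tilde\psi_\sigma$ has mean $b(0)$ and covariance
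\[
K(x)=\av{\tilde\rho(x)\tilde\rho(0)}-b(0)^2 .
\]
By the Cauchy--Schwarz inequality, $|K(x)|\le K_0\equiv K(0)$. Normal ordering changes $K$ by $\lambda^Jp_J(x)b(x)=O(J^{-3/2})$. The spin-summed diagonal of $\lambda^{2J}\cP^JD$ is therefore $K-b^2/g_s+O(J^{-3/2})$, and that of $\per\Gamma_1$ is $n^2+\gamma^2/g_s$. Equations (\ref{iter}) and (\ref{exch}) now give, for all $x$,
\begin{equation}\label{struct}
n^2g_w(x)=\varphi_w(x)^2\big[n^2g_0(x)+K(x)\big]+O(\delta m_2).
\end{equation}
The diagonal of $\cP^JD$ has a gradient $O(J^{-1/2}m_2)$, and $g_0$ and $b$ are Lipschitz. Within the range of the potential, this simplifies Eq.~(\ref{struct}) to
\begin{equation}\label{contact}
n^2g_w(x)=\varphi_w(x)^2\,(I+K_0)+O(\delta m_2),\qquad r\le\delta .
\end{equation}

We can now bound $m_2$. From Eq.~(\ref{struct}),
\[
m_2\le1+3n+\sup n^2g_w\le C(1+K_0)+C\delta m_2 .
\]
Since $m_2$ is finite, $m_2\le C(1+K_0)$ for small $a$. Inserting Eq.~(\ref{contact}) in Eq.~(\ref{born}) and using Eq.~(\ref{size}), we find $caK_0\le Ca+Ca\delta(1+K_0)$. Thus
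\begin{equation}\label{bounded}
K_0\le C,\qquad m_2\le C ,
\end{equation}
and the errors in Eqs.~(\ref{struct}) and (\ref{contact}) are $O(\delta)$ for every admissible $w$.

\medskip
\noindent\emph{Suppression of the Density Fluctuations}: It remains to show that $K_0$ is small for $w=v$. Replacing $v$ by a softer potential is an idea of Dyson \cite{dys}. We make the replacement continuously, along a path on which the unknown $K_0$ drops out.

For $1/2\le\kappa\le1$, let $a_\kappa$ and $\varphi_\kappa$ be the scattering length and the scattering solution of $\kappa v$. Equation (\ref{scat}) gives $0\le\varphi_\kappa-\varphi\le C(1-\kappa)$. By Green's identity,
\begin{equation}\label{green}
8\pi(a-a_\kappa)=(1-\kappa)\int v\varphi\varphi_\kappa=(1-\kappa)\int v\varphi^2+O\big(a(1-\kappa)^2\big).
\end{equation}
Also $8\pi a_\kappa=\kappa\int v\varphi_\kappa\ge8\pi\kappa a$, so that $a/2\le a_\kappa\le a$. The two functions
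\[
\nu_0=\frac{a_\kappa}{2a}\,u,\qquad \nu_1=\tfrac12\kappa v\varphi_\kappa
\]
both have integral $4\pi a_\kappa$. For $0\le\theta\le1$ define
\begin{equation}
\nu_\theta=(1-\theta)\nu_0+\theta\nu_1,\qquad \zeta_\theta=1-\cG\nu_\theta,\qquad w_\theta=\frac{2\nu_\theta}{\zeta_\theta}.
\end{equation}
Then $\zeta_1=\varphi_\kappa$ and $\zeta_0=1-O(a/\delta)$. Hence $c_1\le\zeta_\theta\le1$, with $c_1=\min\{\inf\varphi,1/2\}$, and every $w_\theta$ is admissible if we take $C_*=4/c_1$. By construction, $\zeta_\theta$ is the scattering solution of $w_\theta$, and $w_1=\kappa v$.

The first two $\theta$-derivatives of $w_\theta$ have $L^1$ norms $O(a)$. Denoting the derivative by a dot and using the symmetry of $\cG$, we find
\begin{equation}\label{zero}
\int\dot w_\theta\,\zeta_\theta^2=2\int(\dot\nu_\theta\zeta_\theta-\nu_\theta\dot\zeta_\theta)=2\int(\nu_1-\nu_0)=0 .
\end{equation}
Equations (\ref{var}), (\ref{contact}), (\ref{bounded}), and (\ref{zero}) imply, for any $\theta$ and $\theta'$,
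\[
f[w_{\theta'}]-f[w_\theta]\le Ca\big(\delta|\theta'-\theta|+|\theta'-\theta|^2\big).
\]
Summing over a fine partition of $[0,1]$ in both directions gives $e[\kappa v]=e[w_0]+O(a\delta)$.

For the soft potential $w_0$, both $\int w_0$ and $\int w_0\zeta_0^2$ equal $8\pi a_\kappa[1+O(a/\delta)]$. Since $K_0\ge0$, Eq.~(\ref{contact}) shows that the two bounds on $e[w_0]$ in Eq.~(\ref{born}) agree up to $O(a\delta)$. We conclude that
\begin{equation}\label{free}
e[\kappa v]=4\pi a_\kappa I+O(a\delta),\qquad \tfrac12\le\kappa\le1 .
\end{equation}
For $g_s=1$ this intermediate step reproduces the free energy of Seiringer \cite{s08} and Yin \cite{yin}.

Now apply Eq.~(\ref{var}) with $w=v$ and $w'=\kappa v$. By Eqs.~(\ref{contact}), (\ref{free}), and (\ref{green}),
\begin{align*}
\frac{1-\kappa}2\,(I+K_0)\int v\varphi^2&\le e[v]-e[\kappa v]+Ca\delta\\
&\le\frac{1-\kappa}2\,I\int v\varphi^2+Ca\big[(1-\kappa)^2+\delta\big].
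\end{align*}
Since $\int v\varphi^2\ge ca$, the choice $1-\kappa=\sqrt\delta$ yields
\begin{equation}
K_0\le C\sqrt\delta=Ca^{1/24}.
\end{equation}
Together with $|K(x)|\le K_0$ and Eqs.~(\ref{struct}) and (\ref{bounded}), this completes the proof of Eq.~(\ref{main}).

\medskip
\noindent\emph{Pair Distribution Function}: In the following statements the limit $L\to\infty$ is taken first, in the sense of Eq.~(\ref{main}). Beyond the range of the potential,
\begin{equation}
g(r)=\Big(1-\frac ar\Big)^2\left[1+\frac{F^2(r)-C_0^2}{g_s}\right]+O\big((na^3)^{1/72}\big).
\end{equation}
This proves, to leading order, the factorization proposed in Refs.~\cite{ng,hc}. For $r\gg a$ the bosonic curves of Ref.~\cite{bps} are recovered, whatever the shape of the potential. For $r$ of order $a$ they must be corrected by an amount of order one, since $g(r)$ is then close to $g_0(0)\varphi(r)^2$. The Bose pile thus has a narrow hole at its center.

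The height of the pile is unaffected by this hole in the dilute limit. We have $\varphi\le1$ and $g_0(r)\le g_0(0)$, and both bounds are approached for $a\ll r\ll\Lambda$. Hence, as $na^3\to0$,
\begin{equation}\label{height}
\sup_rg(r)\longrightarrow
\begin{cases}
1+1/g_s&\text{if }T\ge T_c,\\[1mm]
1+\big[2(T/T_c)^{3/2}-(T/T_c)^3\big]/g_s&\text{if }0<T<T_c .
\end{cases}
\end{equation}

It is instructive to compare this with $v=0$ in the same ensemble. There, Wick's theorem gives $g=1+F^2/g_s$, so the height is $1+1/g_s$ at every temperature and $\av{N^2}/\av N^2-1\to C_0^2/g_s$. With the interaction, averaging Eq.~(\ref{main}) over the box gives instead
\[
\limsup_{L\to\infty}\big(\av{N^2}/\av N^2-1\big)\le Ca^{1/24}.
\]
Below $T_c$, the limits $L\to\infty$ and $a\to0$ therefore do not commute. The term $-C_0^2/g_s$, obtained in Ref.~\cite{bps} by a change of ensemble, is the one selected by an arbitrarily dilute repulsion.

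The result has definite limits. It does not cover hard cores, fermions, or $T=0$, and we do not expect the exponent $1/72$ to be optimal. The error is absolute, so the far tail of $g(r)-1$ is not resolved. The quantity $C_0$ is the condensed fraction of the ideal gas, and no statement on long-range order is made. Finally, the experiments \cite{sch,jel} use trapped clouds after expansion, which allows only a qualitative comparison. The reduced bunching seen in the condensate \cite{sch} is consistent with Eq.~(\ref{height}), and an \emph{in situ} measurement on a uniform gas could test its temperature dependence.

\begin{thebibliography}{99}
\bibitem{hbt} R.~Hanbury Brown and R.~Q. Twiss, Nature (London) \textbf{177}, 27 (1956).
\bibitem{sch} M.~Schellekens \emph{et al.}, Science \textbf{310}, 648 (2005).
\bibitem{jel} T.~Jeltes \emph{et al.}, Nature (London) \textbf{445}, 402 (2007).
\bibitem{zuk} R.~M. Ziff, G.~E. Uhlenbeck, and M.~Kac, Phys. Rep. \textbf{32}, 169 (1977).
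\bibitem{bps} J.~Bosse, K.~N. Pathak, and G.~S. Singh, Phys. Rev. E \textbf{84}, 042101 (2011); arXiv:1109.3407.
\bibitem{ll} L.~D. Landau and E.~M. Lifshitz, \emph{Statistical Physics, Part I}, 3rd ed. (Pergamon, Oxford, 1993), \S117.
\bibitem{ng} M.~Naraschewski and R.~J. Glauber, Phys. Rev. A \textbf{59}, 4595 (1999).
\bibitem{hc} M.~Holzmann and Y.~Castin, Eur. Phys. J. D \textbf{7}, 425 (1999).
\bibitem{gcl} P.~Gr\"uter, D.~Ceperley, and F.~Lalo\"e, Phys. Rev. Lett. \textbf{79}, 3549 (1997).
\bibitem{s06} R.~Seiringer, Rev. Math. Phys. \textbf{18}, 233 (2006).
\bibitem{bln} C.~Brennecke, J.~Lee, and P.~T. Nam, arXiv:2310.05448.
\bibitem{dnn} A.~Deuchert, P.~T. Nam, and M.~Napi\'orkowski, arXiv:2501.19396.
\bibitem{dnr} A.~Deuchert, M.~Napi\'orkowski, and B.~Ruba, arXiv:2609.12804.
\bibitem{s08} R.~Seiringer, Commun. Math. Phys. \textbf{279}, 595 (2008).
\bibitem{yin} J.~Yin, J. Stat. Phys. \textbf{141}, 683 (2010).
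\bibitem{bbcd} G.~Basti, C.~Boccato, S.~Cenatiempo, and A.~Deuchert, arXiv:2507.20877.
\bibitem{bos} M.~Brooks, J.~Oldenburg, and D.~Saint Aubin, arXiv:2612.40757.
\bibitem{ly} E.~H. Lieb and J.~Yngvason, Phys. Rev. Lett. \textbf{80}, 2504 (1998); E.~H. Lieb, R.~Seiringer, J.~P. Solovej, and J.~Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation} (Birkh\"auser, Basel, 2005), Theorem 2.4.
\bibitem{lew} M.~Lewin, J. Funct. Anal. \textbf{260}, 3535 (2011).
\bibitem{dav} E.~B. Davies, \emph{Heat Kernels and Spectral Theory} (Cambridge University Press, Cambridge, 1989).
\bibitem{sim} B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed. (American Mathematical Society, Providence, 2005), Chap.~1.
\bibitem{gin} J.~Ginibre, in \emph{Statistical Mechanics and Quantum Field Theory}, edited by C.~DeWitt and R.~Stora (Gordon and Breach, New York, 1971).
\bibitem{su} R.~Seiringer and D.~Ueltschi, Phys. Rev. B \textbf{80}, 014502 (2009).
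\bibitem{nnss} P.~T. Nam, T.~T. Nguyen, I.~Stuhl, and Y.~Suhov, arXiv:2611.21916.
\bibitem{dys} F.~J. Dyson, Phys. Rev. \textbf{106}, 20 (1957).
\end{thebibliography}
\end{document}
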